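\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=20mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\vac}{\varnothing}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{center}
{\LARGE Essential Singularity of the Pressure for Long-Range and Nearest-Neighbor Ising Models at All Subcritical Temperatures}
\end{center}
\begin{center}
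Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the pressure of the ferromagnetic Ising model is infinitely differentiable at $h=0^+$ but has no analytic continuation through $h=0$, for every $\beta>\beta_c$, in two cases: long-range interactions $J_{xy}\asymp|x-y|^{-\alpha}$ with $d<\alpha<2d$ and $d\ge1$, and nearest-neighbor interactions with $d\ge3$. The derivatives grow at least as fast as the droplet picture predicts. This takes Isakov's theorem from very low temperatures up to the critical point, and from finite-range to power-law forces.
\end{abstract}

\section{Introduction}

One of the oldest questions about phase transitions is whether an isotherm can be continued analytically through the condensation point. The theory of van der Waals says that it can, and reads the continuation as a metastable state. This is correct in the Kac limit \cite{LP66}. Andreev \cite{And}, Fisher \cite{Fis} and Langer \cite{Lan} argued that outside that limit it is false. In their picture, rare large droplets of the competing phase create an \emph{essential singularity}: all derivatives of the pressure are finite at the transition, but they grow too fast for analyticity.

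For the Ising ferromagnet, the pressure $p(h)$ is analytic in $\re h>0$ by the Lee--Yang theorem \cite{LY}, and the question concerns the point $h=0$. For nearest-neighbor interactions at low temperature, Martin-L\"of \cite{ML} proved smoothness at $0^+$, and Isakov \cite{Isa} proved that the $j$-th derivative grows like $(j!)^{d/(d-1)}$. Friedli and Pfister extended the absence of analytic continuation to two-phase Pirogov--Sinai models \cite{FP1} and to Kac potentials of finite range \cite{FP2}. These proofs require a very low temperature and an interaction of finite range. They compare the derivatives of contour weights, which have both signs, by means of precise isoperimetric estimates. The analogous result for percolation, due to Kunz and Souillard \cite{KS}, is much simpler because there the relevant series has positive terms.

Power-law interactions $J_{xy}=|x-y|^{-\alpha}$ lie between the finite-range and the mean-field situations. They produce a phase transition even for $d=1$ \cite{Dys}, and their contours are disconnected objects \cite{ABEH}. Affonso, Bissacot, Maia, Rodrigues and Welsch \cite{ABMRW} recently constructed a convergent low-temperature cluster expansion for $\alpha>d\ge2$, and Bissacot and Corsini \cite{BC} did so for $d=1$. The expansion in \cite{ABMRW} allows a small complex field on finitely many sites, which gives access to truncated correlations. Whether the plus phase is analytic in a \emph{uniform} field is exactly the condensation problem for these models.

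We consider translation-invariant couplings $J_{xy}=J_{x-y}=J_{y-x}$ on $\Z^d$ of two kinds.
\begin{description}
\item[(LR)] $d\ge1$, $d<\alpha<2d$, and $c_J|x|^{-\alpha}\le J_x\le C_J|x|^{-\alpha}$ for $x\ne0$, where $c_J>0$. We put $s=\min\{1,\alpha-d\}$.
\item[(NN)] $d\ge3$, and $J$ is the nearest-neighbor interaction. We put $s=1$.
\end{description}
In both cases the \emph{surface energy} $F_Q=\sum_{x\in Q,\,y\notin Q}J_{xy}$ of a cube of side $L\ge2$ is at most $CL^{d-s}\log L$. Our main result is the following.

\begin{theorem}\label{main}
Assume \textup{(LR)} or \textup{(NN)}, and let $\beta>\beta_c$. Every derivative of $p$ has a finite limit as $h\downarrow0$. For every $\gamma<d/(d-s)$ there are $j_k\to\infty$ and $h_k\downarrow0$ such that
\[
|p^{(j_k)}(h_k)|\ge(j_k!)^{\gamma}.
\]
In particular, no function analytic near $0$ agrees with $p$ on an interval $(0,h_*)$.
\end{theorem}

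The exponent $d/(d-s)$ is Isakov's when $s=1$, and it equals $d/(2d-\alpha)$ when $\alpha<d+1$. The theorem has a consequence for the zeros of the partition function.

\begin{corollary}\label{cor}
Under the same assumptions, the limiting distribution of the Lee--Yang zeros on the unit circle does not have a real-analytic density on any arc containing the point $1$ in its interior.
\end{corollary}

To our knowledge, the absence of analytic continuation was not known for (LR) at any temperature, and was known for (NN) only at very low temperature. Our proof does not cover power laws with $\alpha\ge2d$.

The argument avoids isoperimetric constants. We work at a small field $h>0$, on a torus whose side is a power of $1/h$. There the measure splits into a typical part, analytic in a disc much larger than $h$, and a rare part containing defects. Relative to the typical part, the rare part is a power series whose significant coefficients are all positive. We choose a radius at which the sum of this series is $1/8$. Taking the logarithm cannot then cancel it, and a droplet estimate shows that the radius is not much larger than $h$. Finally, we transfer this information to infinite volume.

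Several tools are adapted from earlier work. Restricted ensembles built on a mean-field term appear in Lebowitz, Mazel and Presutti \cite{LMP}. Lemma \ref{LY}(b) follows Lebowitz and Penrose \cite{LP68}, and Lemma \ref{blocks} follows the surface tension argument of Lebowitz and Pfister \cite{LPf}. For (NN) we use the mixing theorem of Duminil-Copin, Goswami and Raoufi \cite{DGR} and a recursion of Martinelli and Olivieri \cite{MO}, in the random-cluster form of Harel and Spinka \cite{HS}. Ott \cite{Ott} used such dynamics to prove analyticity in $\beta$.

In Section 2 we construct the decomposition into a typical part and defects. In Section 3 we deduce Theorem \ref{main} and Corollary \ref{cor} from it.

\section{Expansion in Defects}

\subsection{The Model and Lee--Yang Bounds}

We absorb $\beta$ into the couplings and the field. For couplings $J_{xy}\ge0$ on a finite set and a complex field $g=(g_x)$, the \emph{partition function} is
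\[
Z(g)=\sum_{\sigma}\exp\Big(\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y+g\cdot\sigma\Big),
\]
and $\langle\cdot\rangle$ is the corresponding average. A number in place of $g$ stands for a constant field. The \emph{pressure} $p(h)$ is the limit of $\log Z(h)$ per site. We write $|x|$ and $\|g\|$ for sup norms, $\partial_x=\partial/\partial g_x$, $\sigma_A=\prod_{x\in A}\sigma_x$, $M=\sum_x\sigma_x$, $M_B=\sum_{x\in B}\sigma_x$ and $\bar\sigma_B=M_B/|B|$. The constants $c,C$ may change from line to line and do not depend on $h$.

Let $\mu^+$ be the plus state at zero field, and $\mu^+_{B,t}$ the measure in $B$ with plus boundary condition and field $t$. We fix $\beta>\beta_c$, so that $m=\mu^+(\sigma_0)=p'(0^+)>0$. We use the Griffiths, FKG and Holley inequalities freely; see \cite{FV}. By Raoufi's theorem \cite[Corollary 1]{Rao}, the spontaneous magnetization for the couplings $bJ$ is continuous at $b=1$.

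Put $J^R_x=J_x\mathbf 1_{|x|\le R}$ and $\tau(R)=\sum_{|x|>R}J_x$. By Holley's inequality,
\begin{equation}\label{trunc}
\text{the plus state with couplings $J^R$ and field $t\ge\tau(R)$ dominates $\mu^+$.}
\end{equation}
The same holds with $bJ$ in place of $J$, for $b\le1$.

\begin{lemma}\label{LY}
Consider finite ferromagnets with $\re g_x\ge\psi$ for all $x$, where $0<\psi\le1$.
\begin{enumerate}[(a)]
\item We have $Z(g)\ne0$, $\re\langle\sigma_x\rangle>0$ and $|\langle\sigma_A\rangle|\le(2/\psi)^{|A|}$.
\item If two such systems have range $R$, and their couplings and fields coincide within distance $r$ of $A$, then their values of $\langle\sigma_A\rangle$ differ by at most $(C/\psi)^{|A|+1}e^{-\psi r/R}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first claim is the Lee--Yang theorem. Varying $g_x$ over the right half-plane shows that the part of $Z$ with $\sigma_x=-1$ is smaller in modulus than the part with $\sigma_x=1$. This gives the second claim. A factor $1+u\sigma_x$ with $|u|<\tanh\psi$ amounts to changing $\re g_x$ by less than $\psi$. So the polynomial $u\mapsto\langle\prod_{x\in A}(1+u\sigma_x)\rangle$ has no roots in that disc. Its constant term is $1$, and its coefficient of $u^{|A|}$ is $\langle\sigma_A\rangle$. The third claim follows.

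(b) Multiply every fugacity $e^{-2g_x}$ by $\zeta$. By (a), $\langle\sigma_A\rangle$ is analytic in $|\zeta|\le e^{\psi}$ and bounded there by $(4/\psi)^{|A|}$. In the Mayer expansion, the coefficient of $\zeta^k$ involves only sites within distance $(k+1)R$ of $A$. Bound the remaining coefficients by Cauchy's estimate and put $\zeta=1$.
\end{proof}

\subsection{Complex Weights}

We need three criteria for a complex average not to vanish. We write $\mathbb D_\rho$ for the closed disc of radius $\rho$ about $0$.

\begin{lemma}\label{zero}
Let $\Psi$ be analytic near $\mathbb D_\rho^k$. Let $\cL=\cL_1\otimes\dots\otimes\cL_k$, where $\cL_i$ integrates $z_i$ against a complex measure of nonzero total mass, compactly supported in the open disc. Suppose that, for every $i$ and all values in $\mathbb D_\rho$ of the other variables,
\begin{equation}\label{zerohyp}
\cL_i(e^\Psi)\ne0,\qquad\sum_{j\ge1}\rho^{-j}|\cL_i(z_i^je^\Psi)|\le\tfrac14|\cL_i(e^\Psi)|.
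\end{equation}
Then $\cL(e^\Psi)\ne0$, and $|\cL(fe^\Psi)|\le\sup|f|\,|\cL(e^\Psi)|$ for every $f$ analytic near $\mathbb D_\rho^k$.
\end{lemma}

\begin{proof}
Put $P_if=\cL_i(fe^\Psi)/\cL_i(e^\Psi)$. This function is analytic, and $\cL(e^\Psi P_if)=\cL(e^\Psi f)$. Set $c_j=P_i(z_i^j)$. Comparing Taylor coefficients in $z_i$ gives
\[
P_if=\int_0^{2\pi}f\big|_{z_i=\rho e^{\mathrm i\vartheta}}\Big(1+2\re\sum_{j\ge1}c_j\rho^{-j}e^{-\mathrm ij\vartheta}\Big)\frac{d\vartheta}{2\pi}.
\]
The bracket is a probability density bounded below by $1/2$. Hence $P=P_1\cdots P_k$ acts on the values of $f$ on the torus $\{|z_i|=\rho\text{ for all }i\}$ as a Markov operator with density at least $2^{-k}$. So $P^qf$ converges uniformly, as $q\to\infty$, to a constant $c(f)$ with $|c(f)|\le\sup|f|$. Therefore $\cL(e^\Psi f)=c(f)\cL(e^\Psi)$. The choice $f=e^{-\Psi}$ shows that $\cL(e^\Psi)\ne0$.
\end{proof}

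Let $I_{xy}\ge0$ be couplings on a finite set, with $\sum_yI_{xy}\le\tau$ for all $x$. For complex $u$, expand $\exp(u\sum_{\{x,y\}}I_{xy}\sigma_x\sigma_y)=\sum_Ac_A(u)\sigma_A$ and define
\[
\mathcal D_uf=\sum_Ac_A(u)\Big(\prod_{x\in A}\partial_x\Big)f(0).
\]
Then $\mathcal D_0f=f(0)$. Applied to $z\mapsto Z(g+z)$, the functional $\mathcal D_u$ adds the couplings $uI$.

\begin{lemma}\label{pair}
There is an absolute constant $c_0>0$ with the following property. Let $\Psi$ be analytic near the polydisc $\|z\|\le\rho$, with $|\partial_x\Psi|\le b$ there, where $b\ge1/\rho\ge1$. If $|u|\tau b^2\le c_0$, then $\mathcal D_u(e^\Psi)\ne0$. Moreover $|\mathcal D_u(fe^\Psi)|\le2\sup|f|\,|\mathcal D_u(e^\Psi)|$ for $f$ analytic near the polydisc.
\end{lemma}

\begin{proof}
For $|w_x|\le1/(10b)$, the functionals $\cL_xf=(f+w_x\partial_xf)|_{z_x=0}$ are Cauchy integrals and satisfy \eqref{zerohyp}. So the multi-affine polynomial $\prod_x(1+w_x\partial_x)e^\Psi(0)$ has no zeros for $\|w\|\le1/(10b)$.

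Next, $\sum_Ac_A(u)\prod_{x\in A}w_x$ is a nonzero multiple of
\[
\sum_E\prod_{e\in E}\tanh(uI_e)\prod_{x\in\partial E}w_x,
\]
where $E$ runs over sets of edges and $\partial E$ is the set of vertices of odd degree. This is a hard-core gas of connected edge sets. For $\|w\|\le20b$, its activities are at most $\prod_e800b^2|u|I_e$. By the Koteck\'y--Preiss criterion \cite{KP}, it does not vanish if $c_0$ is small.

If two multi-affine polynomials have no zeros in polydiscs of radii $r_1$ and $r_2$, their coefficientwise product has none in the open polydisc of radius $r_1r_2$. This is the Asano contraction \cite{Asa,Rue}. Here $r_1r_2=2$, and the value of the product at $w\equiv1$ is $\mathcal D_u(e^\Psi)$. This proves the first claim.

Now let $\sup|f|\le1$ and $|\zeta|\le1/2$. After decreasing $c_0$, the first claim applies to $\Psi+\log(1+\zeta f)$, with $\rho/2$ and $3b$ in place of $\rho$ and $b$. So $\mathcal D_u(e^\Psi)+\zeta\mathcal D_u(fe^\Psi)\ne0$ for all these $\zeta$, which is the second claim.
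\end{proof}

\begin{lemma}\label{findep}
Let $(X_i)$ be finitely many complex functions of independent random variables, each sharing variables with at most $\Delta$ others. There is $\delta_0(\Delta)>0$ such that $\E\prod X_i\ne0$ whenever $\|X_i-1\|_{L^{\Delta+1}}\le\delta_0$ for all $i$. Within this class, replacing one $X_i$ by a function $X_i'$ of the same variables changes $\log\E\prod X_i$ by at most $C\|X_i-X_i'\|_{L^{\Delta+1}}$.
\end{lemma}

\begin{proof}
Expanding $\prod(1+(X_i-1))$ gives a hard-core gas of connected index sets $Y$. Split $Y$ into $\Delta+1$ independent families and apply H\"older's inequality. This bounds the activity by $\prod_{i\in Y}\|X_i-1\|_{L^{\Delta+1}}$. For small $\delta_0$, \cite{KP} gives non-vanishing even with $5\delta_0$ in place of $\delta_0$. If $X_i$ is replaced by $X_i+\zeta(X_i'-X_i)$, the expectation is affine in $\zeta$ and has no zero for $|\zeta|\,\|X_i-X_i'\|_{L^{\Delta+1}}\le4\delta_0$. This gives the second claim.
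\end{proof}

\subsection{Partition Function of a Gas of Defects}

The next proposition is the only place where the two models are treated separately.

\begin{proposition}\label{dec}
Fix $\eps\in(0,1/20)$, a sufficiently large $a$, and any $A>0$. For small $h>0$ put $K=h^{-\eps}$ and $R=h^{-a}$. There are a torus $T$ of even side $N\in[R^2,2R^2]$ and a random variable $\xi$, defined jointly with the zero-field model with couplings $J^R$ on $T$, with the following properties.

The variable $\xi$ has a distinguished value $\vac$ and a size $|\xi|\ge0$. The functions $Z_\xi(g)=\E[e^{g\cdot\sigma}\mid\xi]$ have no zeros for $\|g\|<1/K$. In this polydisc, $\Psi^\vac=\log Z_\vac$ and $\Phi_\xi=\log(Z_\xi/Z_\vac)$ satisfy
\begin{align}
|\partial_x\Psi^\vac(g)|&\le K,\tag{D1}\\
|\Phi_\xi(g)-\Phi_\xi(g')|&\le K|\xi|\,\|g-g'\|.\tag{D2}
\end{align}
Finally, if $\Pp_t$ and $\E_t$ denote the joint law tilted by $e^{tM}$, then
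\begin{equation}
\E_t\big[e^{(t-h)|\xi|/K};\ \xi\ne\vac\big]\le h^A\qquad\text{for }h\le t\le1/K.\tag{D3}
\end{equation}
\end{proposition}

In both proofs we tile $T$ by cubes of side $\ell=\lfloor K^{1/C_1}\rfloor$, called \emph{blocks}, where $C_1$ is a large constant. We choose $N$ to be a multiple of $2\ell$. Factors $\ell^C$ are then smaller than $K$, and $|T|e^{-\ell^c}$ is smaller than any power of $h$.

\subsection{The Long-Range Model}

Assume (LR), and put $V=\ell^d$.

\begin{lemma}\label{blocks}
For every $\theta>0$ there are $c,t_0>0$ such that, for cubes $B$ of large side $\ell$,
\[
\mu^+(\bar\sigma_B<m-\theta)\le e^{-c\ell^{2d-\alpha}},\qquad\mu^+_{B,t_0}(\bar\sigma_B>m+\theta)\le e^{-cV}.
\]
\end{lemma}

\begin{proof}
Choose $t_0$ with $p'(2t_0)<m+\theta/2$. Since $V^{-1}\log\mu^+_{B,t_0}(e^{t_0M_B})\to p(2t_0)-p(t_0)$, the second bound follows from Markov's inequality.

For the first bound, note that each site of a finite set $E$ has at least $|E|$ sites of $E^c$ within distance $C|E|^{1/d}$. Hence $F_E\ge c|E|^{2-\alpha/d}$, and $|E\cap B|\le C\ell^{\alpha-d}F_E$. Integrating over level sets, we get
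\begin{equation}\label{sob}
\sum_{x\in B}f_x\le C\ell^{\alpha-d}\sum_{\{x,y\}}J_{xy}|f_x-f_y|
\end{equation}
for finitely supported $f\ge0$.

Choose $b_0<1$ so that the spontaneous magnetization $m_0$ for $b_0J$ is positive and exceeds $m-\theta/8$. Let $\nu=c\ell^{d-\alpha}$ with $c$ small. In a large box with plus boundary condition, and for $0\le q\le1$, let $Z^\pm_q$ and $\langle\cdot\rangle^\pm$ refer to the couplings $(b_0+q(1-b_0))J$ and the field $\pm q\nu\mathbf 1_B$. Put $u_x=\langle\sigma_x\rangle^-/\langle\sigma_x\rangle^+\in[-1,1]$, so that $u=1$ outside the box. Lebowitz's inequality \cite{Leb} states that
\[
\langle\sigma_x\sigma_y\rangle^+-\langle\sigma_x\sigma_y\rangle^-\ge\big|\langle\sigma_x\rangle^+\langle\sigma_y\rangle^--\langle\sigma_y\rangle^+\langle\sigma_x\rangle^-\big|.
\]
The right side is at least $m_0^2|u_x-u_y|$. By \eqref{sob} with $f=1-u$,
\[
\frac d{dq}\log\frac{Z_q^+}{Z_q^-}\ge(1-b_0)m_0^2\sum_{\{x,y\}}J_{xy}|u_x-u_y|+m_0\nu\sum_{x\in B}(1+u_x)\ge2m_0\nu V.
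\]
Integrate over $q$ and let the box grow. This gives
\[
\mu^+(e^{-\nu M_B})\le e^{-2m_0\nu V}\mu^+(e^{\nu M_B})\le e^{(p'(\nu)-2m_0)\nu V}.
\]
As $p'(\nu)\to m$, Markov's inequality gives the bound $e^{-\theta\nu V/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dec} for \textup{(LR)}]
Take $a$ so large that $\tau(R)\le h$ and $R\ge h^{-2}$. Put $\eta=m/100$. A small constant $\theta$ is fixed in Step 2.

\emph{Step 1: the defects.} Choose $\delta>0$ so that the spontaneous magnetization for $(1-\delta)J$ exceeds $m-\theta/2$. Put
\[
\kappa=\delta c_J\ell^{d-\alpha},\qquad\lambda=\kappa V.
\]
Then $\lambda\to\infty$, because $\alpha<2d$. Let $J'$ be obtained from $J^R$ by subtracting $\kappa/V$ from every pair within a block, so that $J'\ge(1-\delta)J^R$. We write $Z'_G(\psi)$ and $\langle\cdot\rangle_{G,\psi}$ for the model with couplings $J'$ on $G\subset T$ and field $\psi$. By \eqref{trunc} and Lemma \ref{LY}(b),
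\begin{equation}\label{intact}
\langle\sigma_x\rangle_{T,\kappa m/2}\ge m-\theta.
\end{equation}

Given $\sigma$, let the variables $y_B$ be independent Gaussians with means $\bar\sigma_B$ and variances $1/\lambda$. The Gaussian density cancels the couplings that we subtracted. So, given $y$, the spins have couplings $J'$ and field $\kappa y_B$ on $B$.

Call $B$ \emph{low} if $y_B<m-\eta$ and \emph{high} if $y_B>m+\eta$. Let $\mathsf L$ and $\mathsf H$ be the sets of such blocks. On a low block, regard the field as $\kappa(m-\eta)$ together with couplings $\kappa(m-\eta-y_B)$ to a ghost vertex of spin $-1$. Open each edge between equal spins with probability $1-e^{-2J_e}$, where $J_e$ is its coupling. Let $U$ be the set of sites connected to the ghost.

A closed edge has a weight that does not depend on the spins. Hence, given $\xi'=(\mathsf L,y|_{\mathsf L},U)$ and in an external field $g$, the remaining variables $y_B\ge m-\eta$ have weight proportional to
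\begin{equation}\label{weight}
\exp\Big(-\frac\lambda2\sum_{B\notin\mathsf L}y_B^2-\sum_{x\in U}\psi_x\Big)Z'_{T\setminus U}(\psi).
\end{equation}
Here $\psi_x=\kappa(m-\eta)+g_x$ on low blocks and $\psi_x=\kappa y_B+g_x$ on any other block $B$. The constant of proportionality does not depend on $g$. Define
\[
m_B(\psi)=\frac1V\Big(\sum_{x\in B\setminus U}\langle\sigma_x\rangle_{T\setminus U,\psi}-|B\cap U|\Big),
\]
and call $B$ \emph{damaged} if $m_B(\kappa m/2)<m-2\theta$.

Switch off the edges touching $U$ gradually, in the constant field $\kappa m/2$. The derivative of $\langle M\rangle$ in a coupling $J'_e$ equals the derivative of $\langle\sigma_e\rangle$ in the field. This is at most $C\kappa^{-3}$, by Lemma \ref{LY}(a) and Cauchy's estimate. So $\langle M\rangle$ decreases by at most $\ell^C|U|$, and no single magnetization increases. By \eqref{intact}, at most $\ell^C|U|$ blocks are damaged.

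Let $\mathsf F$ be the set of low, high or damaged blocks, and put
\[
\xi=(\mathsf F,y|_{\mathsf F},U),\qquad|\xi|=|U|+|\mathsf L|+\sum_{B\in\mathsf H}(1+y_B).
\]
The value $\vac$ corresponds to $\mathsf L=\mathsf H=\emptyset$, in which case $U$ and $\mathsf F$ are empty.

\emph{Step 2: analyticity.} Let $\|g\|\le\kappa m/10$, and let each $z_B=y_B-m$ range over $\mathbb D_{m/10}$. Let $\Psi_\xi(z,g)$ be the logarithm of \eqref{weight}, with the recorded values of $y$ on $\mathsf F$ and without their Gaussian factors. It does not depend on $z_B$ for $B\in\mathsf F$. Then $Z_\xi(g)$ is a constant multiple of $\cL(e^{\Psi_\xi})$, where each $\cL_B$ is Lebesgue measure on $[-\eta,\eta]$.

We check \eqref{zerohyp}, which is immediate for $B\in\mathsf F$. Let $B\notin\mathsf F$. For $|\zeta|\le3/2$, the field $\re\psi+\zeta\im\psi$ has real part at least $\kappa m/2$. So $m_B$, evaluated at this field, is an analytic function of $\zeta$ with real part at least $-1$. For real $\zeta$ it is at least $m-2\theta$, since $B$ is not damaged. It is also at most $m+2\theta$, by comparison with $\mu^+_{B,t_0}$ and Lemma \ref{blocks}. Functions with real part bounded below form a normal family. Taking $\zeta=\mathrm i$, we get $|m_B(\psi)-m|\le\theta'$, where $\theta'\to0$ as $\theta\to0$.

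As a function of $z=z_B$, write $\Psi_\xi=-\lambda S(z)$. Then $S'(z)=y_B-m_B(\psi)$, so $|S'(z)-z|\le\theta'$. By Rouch\'e's theorem and Cauchy's estimate, $S'$ has a zero $z_*$ with $|z_*|\le\theta'$, and
\[
S(z)-S(z_*)=\tfrac12(z-z_*)^2(1+O(\theta'))\qquad\text{for }|z|\le\eta.
\]
Replace $[-\eta,\eta]$ by the two segments from $-\eta$ to $z_*$ to $\eta$. By Laplace's method, both $|\int e^{-\lambda S}dz|$ and $\int|e^{-\lambda S}||dz|$ equal $|e^{-\lambda S(z_*)}|\sqrt{2\pi/\lambda}\,(1+o(1))$, uniformly as $\theta'\to0$ and $\lambda\to\infty$. For $\theta$ small and $\ell$ large we conclude that $\cL_B(e^{\Psi_\xi})\ne0$ and
\[
|\cL_B(z^je^{\Psi_\xi})|\le2\eta^j|\cL_B(e^{\Psi_\xi})|.
\]
Since $\sum_{j\ge1}2\cdot10^{-j}<1/4$, \eqref{zerohyp} holds, and $Z_\xi(g)\ne0$ by Lemma \ref{zero}.

Lemma \ref{zero} with $f=\langle\sigma_x\rangle_{T,\psi}$ gives $|\partial_x\Psi^\vac|\le C/\kappa$, which is (D1). To pass from $\Psi_\vac$ to $\Psi_\xi$, switch off the edges touching $U$, remove the spins of $U$, and move the fields on $\mathsf F$ linearly. The real parts of the fields stay above $\kappa m/2$. Lemma \ref{LY}(a) therefore gives $|\re(\Psi_\xi-\Psi_\vac)|\le\ell^C|\xi|$. Apply Lemma \ref{zero} to $\Psi_\vac$ with $f=e^{\Psi_\xi-\Psi_\vac}$, and to $\Psi_\xi$ with $1/f$. We find that $\re\Phi_\xi(g)$ oscillates by at most $\ell^C|\xi|$ over $\|g\|\le\kappa m/10$. The Borel--Carath\'eodory inequality on complex lines gives (D2).

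\emph{Step 3: the size of the defects.} Let $h\le t\le1/K$. We claim that
\begin{equation}\label{rare}
\Pp_t(|y_B-m|>\eta/2)\le e^{-\ell^c},\qquad\E_t\exp\sum_{B\in\mathsf H}(1+y_B)\le2.
\end{equation}
By Lemma \ref{LY}(b), the law of the spins in $B$ is within $e^{-\ell}$ of its infinite-volume counterpart. So \eqref{trunc}, Lemma \ref{blocks} and a Gaussian tail bound control the downward deviations of $y_B$. Conditionally on the spins outside $B$, the law in $B$ is dominated by $\mu^+_{B,t_0}$. This controls the upward deviations. It also bounds the conditional mean of $e^{1+y_B}\mathbf 1_{B\in\mathsf H}$ by $e^{-c\lambda}$, and the second estimate follows by integrating one block at a time.

Now fix $\xi'$, and compare \eqref{weight} at $g=t$ with the same weight for $\mathsf L=\emptyset$. Give $y_B$ the value $m-\eta$ on $\mathsf L$. The logarithmic derivative of the weight in $y_B$ is $\lambda(m_B(\psi)-y_B)$. By Griffiths' inequality, $m_B$ increases with the field and decreases with $U$. By Holley's criterion, the two laws can be coupled with the first $y$ below the second.

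In the second law, $y_B\ge m-\eta/2$ with probability at least $1/2$, by \eqref{rare}. On that event, the magnetization of each site of a block $B\in\mathsf L$ is larger by at least $c\kappa$. This follows from FKG and the identity $\langle\sigma_x\rangle=\langle\tanh(\sum_{x'}J'_{xx'}\sigma_{x'}+\psi_x)\rangle$. The spins of $U$ equal $-1$. Therefore
\[
\E_t[M\mid\xi']\le\E_t[M\mid\mathsf L=\emptyset]-v,\qquad v=|U|+c\kappa|\mathsf L|.
\]
Integrating this inequality from $h$ to $t$ gives
\[
\frac{\Pp_t(d\xi')}{\Pp_t(\mathsf L=\emptyset)}\le e^{-(t-h)v}\,\frac{\Pp_h(d\xi')}{\Pp_h(\mathsf L=\emptyset)}.
\]
Hence $\E_te^{(t-h)v}\le2$. Also $\Pp_t(\xi\ne\vac)\le|T|e^{-\ell^c}$. H\"older's inequality, applied to these two bounds and the second bound in \eqref{rare}, gives (D3).
\end{proof}

\subsection{The Nearest-Neighbor Model}

Assume (NN). We use the FK--Ising measure, and write $\phi^1_r$ and $\phi^0_r$ for its wired and free versions in a box of radius $r$. For a block $B$, let $kB$ be the concentric cube of side $k\ell$. Two known facts hold for all $\beta>\beta_c$.
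\begin{description}
\item[(F1)] For an edge $e$ at the center of the box, $\phi^1_r(e\text{ open})-\phi^0_r(e\text{ open})\le e^{-cr}$ for large $r$ \cite{DGR}.
\item[(F2)] For any boundary condition, with probability at least $1-e^{-c\ell}$, the configuration in $5B$ has exactly one cluster of diameter at least $\ell/10$, and this cluster contains a crossing of $B$ \cite{Pis,Bod}. We call it the \emph{large cluster} of $B$.
\end{description}

A \emph{sweep} updates all edges in a fixed order by the monotone heat-bath rule, using independent uniform variables. In a box, the \emph{upper} chain has wired boundary condition and starts fully open. The \emph{lower} chain has free boundary condition and starts fully closed. Let $\varrho(k,r)$ be the largest probability, over all orders, that they disagree at a central edge of a box of radius $r$ after $k$ sweeps. It decreases in $k$ and in $r$.

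\begin{lemma}\label{coal}
For large $\ell$, we have $\varrho(\ell,\ell)\le e^{-c\sqrt\ell}$.
\end{lemma}

\begin{proof}
Run both chains in the box of radius $2r$ for $k$ sweeps. They disagree somewhere in the box of radius $r$ with probability at most $Cr^d\varrho(k,r)$. In that case they disagree at the central edge $e$ after $k$ more sweeps with conditional probability at most $\varrho(k,r)$.

At time $k$, also start two chains in the smaller box: a wired chain $\omega^1$ from the lower configuration, and a free chain $\omega^0$ from the upper one. Their laws remain below $\phi^1_r$ and above $\phi^0_r$, respectively. So $\E[\omega^1(e)-\omega^0(e)]\le e^{-cr}$ at time $2k$. If the original chains agreed in the smaller box at time $k$, they stay between $\omega^0$ and $\omega^1$. Otherwise $\omega^0(e)>\omega^1(e)$ at time $2k$ with conditional probability at most $\varrho(k,r)$. Hence
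\[
\varrho(2k,2r)\le e^{-cr}+Cr^d\varrho(k,r)^2.
\]
For large $r$, the bound $\varrho(k,r)\le e^{-\sqrt r}$ thus passes from $(k,r)$ to $(2k,2r)$. By (F1), it holds for some large $r$ and some $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dec} for \textup{(NN)}]
\emph{Step 1: good cells.} Run the stationary chain on $T$ up to time $0$. Group the sweeps into \emph{layers} of $\ell$ sweeps, numbered $0,1,2,\dots$ backwards in time. At time $0$, a cluster of diameter less than $\ell/10$ takes the sign attached to its first vertex, from an independent uniform family indexed by the vertices. Every other cluster takes a further independent uniform sign. The resulting spins have the zero-field Ising law.

A \emph{cell} $(B,i)$ carries the uniform variables of the edges of $B$ in layer $i$. For $i=0$ it also carries the signs attached to the vertices of $B$. Start the upper and lower chains in $9B$ at the beginning of layer $i+1$. The cell is \emph{good} if they agree on $5B$ throughout layer $i$, and their common value has the property in (F2) at every step. This event depends on $2\cdot9^d$ cells. By Lemma \ref{coal} and (F2), its complement has probability at most $\delta=e^{-\ell^{1/3}}$. In a good cell, the chain on $T$ coincides with these two chains on $5B$. The large clusters of adjacent good blocks are connected to each other.

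If $(B,0)$ is good and $x\in B$, let $\sigma^\pm_x$ be $\pm1$ when $x$ is in the large cluster, and the sign of the cluster of $x$ otherwise. If $(B,0)$ is not good, put $\sigma_x^\pm=0$. These are local functions of the cells, and
\begin{equation}\label{locmean}
\E\sigma_x^+=-\E\sigma_x^-\ge m-\delta\ge m/2.
\end{equation}

\emph{Step 2: the defects.} Let $k$ be the first layer in which all cells are good. Let $\cP$ be the union of the blocks that are bad in some layer $i<k$. The \emph{column} of a block consists of its cells in layers $0,\dots,k+1$. Reveal all columns within distance $10\ell$ of $\cP$.

We then repeat the following step, as in \cite{Beck}. Suppose that some cell in a layer $i\le k$ depends on an unrevealed column and has probability at least $\sqrt\delta$ of being bad, under the product measure given the revealed variables. Then reveal all columns within distance $10\ell$ of the first such cell.

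The revealed variables and the set $\cP$ determine the evolution on $\cP$ from the end of layer $k$ onwards. Indeed, they determine the configuration on $\cP$ at the initial time. They also determine, at all times, the configuration on $5B$ for each $B\not\subset\cP$ within distance $2\ell$ of $\cP$. To update any other edge of $\cP$, we must know whether its endpoints are connected without it. An open excursion outside $\cP$ either stays in one of the known cubes $5B$, or joins the large clusters of two blocks that touch $\cP$ and lie in the same component of $T\setminus\cP$. Conversely, any two such large clusters are connected inside the cubes $5B$ with $B\not\subset\cP$. So the answer is determined by what is known. For the same reason, we know at time $0$ which vertices of $\cP$, and which large clusters of blocks outside $\cP$, belong to a common cluster.

Let $\xi$ record $k$, the bad cells in layers $i<k$, the revealed variables, and the signs of the clusters of diameter at least $\ell/10$. The value $\vac$ means that $k=0$ and the unique such cluster has sign $+$. Thus $\Pp(\vac)\ge1/3$. Given $\xi$, the following holds.
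\begin{itemize}
\item The spins on $\cP$ are fixed. On any other block $B$, the spins equal $\sigma^{\varsigma(B)}$, with a sign $\varsigma(B)$ determined by $\xi$.
\item The unrevealed variables in layers $0,\dots,k+1$ have the product law, conditioned on all the remaining cells in layers $i\le k$ being good. Before this conditioning, each of these cells is bad with probability at most $\sqrt\delta$.
\end{itemize}
Let $w$ be $k$ plus the number of revealed columns. Let $v$ be the number of sites in blocks outside $\cP$ with $\varsigma(B)=-$. Put $|\xi|=v+w$.

Call a cell \emph{dangerous} if its conditional probability of being bad, given some subset of the cells on which it depends, is at least $\sqrt\delta$. This is a local event of probability at most $C\sqrt\delta$. If $\mathcal N$ counts the dangerous cells in layers $i\le k$, then $k\le\mathcal N$ and $w\le C\mathcal N$. The event $\mathcal N\ge q$ requires $q$ dangerous cells in layers $0,\dots,q$. By finite dependence, its probability is at most $(C|T|\delta^c)^q$. Hence
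\begin{equation}\label{wtail}
\E[e^{2w};\ w>0]\le h^{A+1}.
\end{equation}

\emph{Step 3: the estimates.} Let $\|g\|\le c\ell^{-d}$, and let $\E'$ be the product measure on the unrevealed variables. Lemma \ref{findep} applies to the indicators of the good cells, each multiplied in layer $0$ by $\exp\sum_{x\in B}g_x\sigma_x^{\varsigma(B)}$. It shows that $Z_\xi(g)\ne0$. Dropping one indicator changes the logarithm by at most $C\delta^c$, so
\begin{equation}\label{dropind}
\log Z_\xi(g)=\sum_{x\in\cP}g_x\sigma_x+\log\E'\exp\Big(\sum_{B\not\subset\cP}\sum_{x\in B}g_x\sigma_x^{\varsigma(B)}\Big)+O\big(h^2(k+1)\big).
\end{equation}
By Lemma \ref{findep}, changing $g$ within one block changes $\Psi^\vac$ by at most $C$. Cauchy's estimate gives (D1).

Let $\xi\ne\vac$, so that $v+w\ge1$. In \eqref{dropind}, remove the factors of the blocks that depend on a revealed column or have $\varsigma(B)=-$. Remove the factors of the same blocks, and of the blocks in $\cP$, from the expression for $\vac$. The remaining expectations are identical. Thus the main terms for $\xi$ and $\vac$ differ by at most $C(v+w)$, and Cauchy's estimate gives (D2).

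For a constant field, \eqref{locmean} shows that the derivative at $0$ of this difference is at most $-mv+C\ell^dw$. Therefore, for $h\le t\le1/K$,
\[
\Phi_\xi(t)\le t(-mv+C\ell^dw)+C(\ell^{2d}t^2+h^2)(v+w)\le-\tfrac12mtv+w.
\]
The left side of (D3) is then at most $3\E[e^{2w-mhv/4};\ \xi\ne\vac]$. If $\xi\ne\vac$ and $w=0$, then $v=|T|$. So (D3) follows from \eqref{wtail}.
\end{proof}

\section{Derivatives of the Pressure}

We first fix the parameters. Let $\eps\in(0,1/20)$, let $h$ be small, and put $K=h^{-\eps}$. Let $Q$ be a cube of side $\lceil(K^2/h)^{1/s}\rceil$, so that $F_Q\le h|Q|/K$. Put
\[
n=\lceil hK^2|Q|\rceil,\qquad\rho=h^2/n,\qquad r_1=hK^3.
\]
Note that $r_1\le K^{-17}$ and $h|Q|\to\infty$. Choose $a$ so large that Proposition \ref{dec} applies and $R=h^{-a}$ satisfies
\begin{equation}\label{R}
R\ge|Q|,\qquad R\ge n/h^2,\qquad\tau(R)\le h\rho^2/n.
\end{equation}
Let $n_*$ be any integer, independent of $h$, with $K^{n_*}\ge n(2R^2)^d/h$ for small $h$. Apply Proposition \ref{dec} with $A=2n_*+4$. All $o(1)$ terms refer to $h\to0$.

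For a function $f$ of the field, let $f_j(z)$ be the coefficient of $t^j$ in $f(2h-t+z)$, where $t$ is a number and $z$ is a field. Define
\[
\|f\|_{r,z}=\sum_{j=0}^n|f_j(z)|r^j,\qquad\|f\|^\hi_{r,z}=\sum_{n_*<j\le n}|f_j(z)|r^j.
\]
We omit $z$ when $z=0$. The first seminorm is submultiplicative. By Cauchy's estimate, it is at most twice the supremum of $|f(2h-t+z)|$ over $|t|\le2r$.

On $T$, the partition function can be written as
\begin{equation}\label{Xi}
Z(g)=\mathrm{const}\cdot e^{\Psi^\vac(g)}\big(1+\Xi(g)\big),\qquad\Xi(g)=\int e^{\Phi_\xi(g)}\pi(d\xi),
\end{equation}
where $\pi$ is the law of $\xi$ restricted to $\xi\ne\vac$ and divided by $\Pp(\vac)$. Since $e^{\Phi_\xi(t)}\pi(d\xi)=\Pp_t(d\xi)/\Pp_t(\vac)$, (D3) gives
\begin{equation}\label{tail}
\int e^{\Phi_\xi(t)+(t-h)|\xi|/K}\pi(d\xi)\le2h^A\qquad\text{for }h\le t\le1/K.
\end{equation}

\subsection{Activity Bounds}

Let $S(r)=\int\|e^{\Phi_\xi}\|_r\,\pi(d\xi)$. The next lemma says that there is almost no cancellation between different defects, and that their total contribution is large at radius $r_1$.

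\begin{lemma}\label{pos}
For $r\le r_1$, we have $S(r)-o(1)\le\|\Xi\|_r\le S(r)$. Moreover, $S(0)=o(1)$ and $S(r_1)\ge1$.
\end{lemma}

\begin{proof}
Put $\varphi(t)=\Phi_\xi(2h-t)-\Phi_\xi(2h)$, and write
\[
\varphi'(t)=D+\sum_{k\ge1}c_kt^k,\qquad e^{\varphi(t)}=\sum_{j\ge0}a_jt^j.
\]
All these coefficients are real. By (D2), $|c_k|\le K|\xi|(2K)^k$. Call $\xi$ \emph{regular} if $D\ge|\xi|/(2K)$.

\emph{Irregular defects.} For such $\xi$ and $t_1=K^{-4}$,
\[
\varphi(-t_1)\ge-Dt_1-2K^2|\xi|t_1^2\ge-\frac{3t_1|\xi|}{4K}.
\]
So \eqref{tail} at $t=2h+t_1$ gives
\begin{equation}\label{irr}
\int_{\text{irregular}}e^{\Phi_\xi(2h)+|\xi|/(4K^5)}\pi(d\xi)\le2h^A.
\end{equation}
By (D2), $\|e^{\Phi_\xi}\|_r\le2e^{\Phi_\xi(2h)+2rK|\xi|}$. Hence irregular defects contribute at most $4h^A$ to $S(r)$.

\emph{Regular defects.} We show by induction that
\begin{equation}\label{aj}
a_j\ge\frac D{2j}a_{j-1}>0\qquad\text{for }1\le j\le\frac{|\xi|}{64K^4}.
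\end{equation}
We have $a_0=1$ and $ja_j=Da_{j-1}+\sum_{k=1}^{j-1}c_ka_{j-1-k}$. The induction hypothesis gives $a_{j-1-k}\le(2j/D)^ka_{j-1}$. So the sum is at most
\[
a_{j-1}K|\xi|\sum_{k\ge1}(4Kj/D)^k\le a_{j-1}\frac{8K^2|\xi|j}D\le\frac D2a_{j-1}
\]
in absolute value, which proves \eqref{aj}.

For $j>|\xi|/(64K^4)$, Cauchy's estimate at radius $K^{-6}$ gives $|a_j|\le K^{6j}e^{|\xi|/K^5}\le(2K^6)^j$. These terms contribute at most $1$ to $\sum_j|a_j|r^j$. Thus
\[
\sum_{j\le n}a_jr^j\ge\sum_{j\le n}|a_j|r^j-2.
\]
Multiply by $e^{\Phi_\xi(2h)}$ and integrate. With \eqref{tail} and the bound on irregular defects, we get $\sum_{j\le n}\Xi_j(0)r^j\ge S(r)-12h^A$. This proves the first claim, the upper bound being the triangle inequality. Also $S(0)\le2h^A$.

\emph{A droplet.} Let $g^-$ equal $-2h$ on $Q$ and $2h$ elsewhere. Flipping the spins of $Q$ shows that $Z(g^-)\ge e^{-2F_Q}Z(2h)$. By (D3), \eqref{trunc} and Lemma \ref{LY}(b),
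\[
\partial_x\Psi^\vac(2h)=\E_{2h}[\sigma_x\mid\vac]\ge m-o(1).
\]
By (D1) and Cauchy's estimate, $\partial_x\Psi^\vac$ varies by $O(K^2h)$ over $\|g\|\le2h$. So it is at least $m/2$ for real $g$ in this set, and $\Psi^\vac(2h)-\Psi^\vac(g^-)\ge2mh|Q|$. By \eqref{Xi},
\begin{equation}\label{droplet}
1+\Xi(g^-)\ge e^{2mh|Q|-2F_Q}\ge e^{mh|Q|}.
\end{equation}

Put $q=\min\{|\xi|,|Q|\}$. By (D2), and because the spins are bounded,
\[
\Phi_\xi(g^-)-\Phi_\xi(2h)\le\min\{4hK|\xi|,\,8h|Q|\}\le4hKq.
\]
By \eqref{irr}, irregular defects contribute at most $2h^A$ to $\Xi(g^-)$. For a regular defect, let $k=\lfloor hK^2q/4\rfloor$. Then $k\le n$, $k\le|\xi|/(64K^4)$ and $k\le Dr_1/2$. By \eqref{aj},
\[
\sum_{j\le n}|a_j|r_1^j\ge\sum_{j\le k}\frac{k^j}{j!}\ge2^k\ge\tfrac12e^{4hKq}.
\]
Hence $\Xi(g^-)\le2S(r_1)+2h^A$, and \eqref{droplet} gives $S(r_1)\ge1$.
\end{proof}

By continuity, we may now fix $r\in(0,r_1)$ with $S(r)=1/8$. Let $\Psi=\log Z$ on $T$.

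\begin{proposition}\label{torus}
For small $h$ and $\|z\|\le\rho$,
\[
\|\Psi\|^\hi_r\ge\tfrac1{12},\qquad\|\Psi\|^\hi_{r,z}\le1,\qquad|\partial_x\Psi_j(z)|\le2K(2K)^j\quad\text{for }j\le n_*.
\]
\end{proposition}

\begin{proof}
By (D2), $\|e^{\Phi_\xi}\|_{r,z}\le e^{2\rho K|\xi|}\|e^{\Phi_\xi}\|_r$. The factor is at most $2$ when $|\xi|\le1/(4\rho K)$. For larger defects, Cauchy's estimate at radius $h/(4K^2)$ gives
\[
\|e^{\Phi_\xi}\|_{r,z}\le(n+1)(4K^5)^ne^{\Phi_\xi(2h)+h|\xi|/(2K)}\le e^{\Phi_\xi(2h)+h|\xi|/K},
\]
since $h|\xi|/K\ge n/(4hK^2)$. With \eqref{tail}, we obtain $\|\Xi\|_{r,z}\le1/4+2h^A\le1/3$. The power series of the logarithm and Lemma \ref{pos} now give
\[
\|\log(1+\Xi)\|_{r,z}\le\tfrac12,\qquad\|\log(1+\Xi)\|_r\ge\tfrac18-o(1)-\sum_{k\ge2}\frac{8^{-k}}k\ge\tfrac1{10}.
\]

By (D2) and \eqref{tail}, $|\log(1+\Xi(g))|\le4h^A$ for $\|g-2h\|\le h/K^2$. By Cauchy's estimate and the choice of $A$, the coefficients of $\log(1+\Xi)$ of order at most $n_*$ are $o(1)$, and so are their derivatives in $z_x$. On the other hand, (D1) gives
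\[
|\partial_x\Psi^\vac_j(z)|\le K(2K)^j,\qquad\|\Psi^\vac\|^\hi_{r,z}\le|T|\sum_{j>n_*}(2Kr)^j=o(1).
\]
The three claims follow from \eqref{Xi}.
\end{proof}

\subsection{The Infinite-Volume Limit}

It remains to enlarge the torus and to restore the couplings of range larger than $R$. Write $p_j=(-1)^jp^{(j)}(2h)/j!$.

\begin{proposition}\label{inf}
For small $h$,
\[
\sum_{n_*<j\le n}|p_j|r^j\ge\frac1{20|T|},\qquad|p_j|\le3(4K)^j\quad\text{for }1\le j\le n_*.
\]
\end{proposition}

\begin{proof}
Let $T'$ be a large torus whose side is a multiple of $N$, and put $W=|T'|/|T|$. Let $\widetilde\Psi$ be the logarithm of the partition function with couplings $J^R$ on $T'$.

\emph{Step 1: enlarging the torus.} Suppose that fields $z$ on $T'$ and $z'$ on $T$, both bounded by $\rho$, coincide within distance $N/8$ of $x$. By Lemma \ref{LY}(b) and Cauchy's estimate,
\begin{equation}\label{loc}
|\partial_x\widetilde\Psi_j(z)-\partial_x\Psi_j(z')|\le Ch^{-2}(2/h)^je^{-hN/(8R)}.
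\end{equation}
By \eqref{R}, $hN/R\ge n/h$. So this error is smaller than any power of $h$, uniformly in $j\le n$.

We have $j\Psi_j=-\sum_x\partial_x\Psi_{j-1}$, and likewise for $\widetilde\Psi$. Translation invariance then gives $\|\widetilde\Psi\|^\hi_r=W(\|\Psi\|^\hi_r+o(1))$. For a general $z$, tile $T'$ by $2^dW$ cubes of side $N/2$ and switch on $z$ one cube at a time. By \eqref{loc}, each increment of the coefficients of $\widetilde\Psi$ equals an increment of those of $\Psi$, up to a negligible error. Its contribution to $\|\widetilde\Psi\|^\hi_{r,z}$ is thus at most $3$, by Proposition \ref{torus}.

Define
\[
\Psi^\lo(t,z)=\sum_{j\le n_*}\widetilde\Psi_j(z)t^j,\qquad\Psi^\hi(t,z)=\sum_{n_*<j\le n}\widetilde\Psi_j(z)t^j.
\]
For $\|z\|\le\rho/2$, the above, Proposition \ref{torus} and Cauchy's estimate in $z_x$ give
\begin{align}
|\partial_x\Psi^\lo|&\le6K,&|\partial_t\Psi^\lo|&\le6K|T'|&&\text{for }|t|\le1/(4K),\label{lo}\\
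|\partial_x\Psi^\hi|&\le3/\rho,&|\Psi^\hi|&\le CW&&\text{for }|t|\le r.\label{hi}
\end{align}

\emph{Step 2: restoring the tail.} Let $I$ be the periodization of $J-J^R$ on $T'$. We apply Lemma \ref{pair} in the variables $z$, with radius $\rho/2$ and $b=4/\rho$. By \eqref{R}, it holds for $|u|\le\Theta=cn/h$. So we can define
\[
H(t)=\log\mathcal D_1\big(e^{\Psi^\lo}\big),\qquad G(u,t)=\int_0^1\frac{\mathcal D_u(\Psi^\hi e^{\Psi^\lo+q\Psi^\hi})}{\mathcal D_u(e^{\Psi^\lo+q\Psi^\hi})}\,dq,
\]
the first for $|t|\le1/(4K)$, and the second for $|t|\le r$ and $|u|\le\Theta$. Both functions are analytic, and
\[
H(t)+G(1,t)=\log\mathcal D_1\big(e^{\Psi^\lo+\Psi^\hi}\big).
\]
Up to order $t^n$, the right side is the logarithm of the partition function on $T'$ with the full periodized couplings and field $2h-t$. Denote its coefficients by $|T'|p_j^{T'}$.

By Lemma \ref{pair} and \eqref{lo}, $|H'(t)|\le12K|T'|$. So the coefficient $H_j$ of $t^j$ satisfies $|H_j|\le3(4K)^j|T'|$ for $j\ge1$, and
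\[
\sum_{j>n_*}|H_j|r^j=o(1)W.
\]
By Lemma \ref{pair} and \eqref{hi}, $|G|\le CW$. Also $G(0,t)=\Psi^\hi(t,0)$. The Schwarz lemma in $u$ gives $|G(1,t)-\Psi^\hi(t,0)|\le CW/\Theta$ for $|t|\le r$. Since $n/\Theta=O(h)$, Cauchy's estimate and Proposition \ref{torus} yield
\[
|T'|\sum_{n_*<j\le n}|p_j^{T'}|r^j\ge\|\widetilde\Psi\|^\hi_r-o(1)W\ge W/20.
\]
For $1\le j\le n_*$, the coefficient of $t^j$ in $G$ vanishes, so $|p_j^{T'}|\le3(4K)^j$.

These bounds are uniform in $T'$. As $T'$ grows with $h$ fixed, $p_j^{T'}\to p_j$ by Lemma \ref{LY}(a) and Vitali's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Given $j\ge1$, take $\eps<1/(20j)$ and $n_*\ge j$. Proposition \ref{inf} gives $p^{(j)}(h)=O(h^{-1/20})$ as $h\downarrow0$. So every derivative is integrable near $0$, and hence every derivative has a finite limit there.

Let $1<\gamma<d/(d-s)$. By Proposition \ref{inf} and the choice of $n_*$, there is $j\in(n_*,n]$ with
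\[
|p_j|\ge\frac{r^{-j}}{20n|T|}\ge(hK^4)^{-j}=h^{-(1-4\eps)j}.
\]
Moreover, $n\le h^{-(d-s)/s-C\eps}$, with $C$ depending only on $d$ and $s$. Since $\gamma-1<s/(d-s)$, for small $\eps$ we have $h^{-(1-4\eps)}\ge n^{\gamma-1}\ge j^{\gamma-1}$. Therefore
\[
|p^{(j)}(2h)|\ge j!\,j^{(\gamma-1)j}\ge(j!)^\gamma.
\]
We can take $n_*$ arbitrarily large, and then $h$ arbitrarily small. This gives the sequences $j_k$ and $h_k$. An analytic continuation through $0$ would imply $|p^{(j)}(h)|\le C^{j+1}j!$ for all $j$ and all small $h>0$, which is now excluded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\nu$ be the limiting distribution of the zeros in the variable $\zeta=e^{-2h}$. Factoring the partition function and passing to the limit gives
\[
p'(h)=\int\frac{\omega+\zeta}{\omega-\zeta}\,\nu(d\omega)\qquad\text{for }|\zeta|<1.
\]
Suppose that $\nu$ had a real-analytic density on an arc around $1$. Pushing that part of the contour out of the unit disc would continue $p'$ analytically through $h=0$. This contradicts Theorem \ref{main}.
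\end{proof}

\section{Concluding Remarks}

We have shown that the plus phase ends at an essential singularity at every subcritical temperature, both for power-law interactions with $d<\alpha<2d$ and for nearest-neighbor interactions. In particular, for $d<\alpha<2d$, the expansions of \cite{ABMRW,BC} cannot be extended to an analytic expansion in a uniform field around $h=0$, however low the temperature.

Two questions remain. The first is the range $\alpha\ge2d$. Section 3 applies to any ferromagnet with $m>0$ and a polynomially decaying tail for which Proposition \ref{dec} holds. Our long-range proof of that proposition needs the block variables $y_B$ to concentrate, and this requires $\alpha<2d$. The second is the exact growth of the derivatives. Our lower bound holds along a sequence of orders and at fields tending to $0$. We have not proved a matching upper bound, or the divergence of the Taylor series at $0^+$ itself, which Isakov obtained at low temperature.

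\end{document}
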